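\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\sR}{\mathscr R}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Automatic continuity for theta correspondences]{Automatic continuity for theta correspondences over $\mathbb R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Howe's theta correspondence over $\R$ has a smooth form and an algebraic form. Bao and Sun deduced from the conservation relations that the two agree for dual pairs without a quaternionic factor of type I. We give a short direct proof, by estimating a three-term recurrence in the Fock model. It treats all dual pairs at once, the quaternionic ones included.
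\end{abstract}

\maketitle

\section{Introduction}

Howe \cite{Ho} proved two duality theorems for a real reductive dual pair, one for smooth representations and one for Harish-Chandra modules. Bao and Sun \cite{BS} showed that the resulting correspondences are the same when the pair has no quaternionic irreducible factor of type I. The purpose of this note is to obtain their theorem, without that restriction, from an elementary estimate.

We first fix the setting. Let $(W,\langle\,,\,\rangle_W)$ be a nonzero finite-dimensional real symplectic space, and let $x\mapsto x^\tau$ be the adjoint on $\End_\R(W)$ for its form. Take two $\tau$-stable semisimple subalgebras $A,A'\subset\End_\R(W)$, each the centralizer of the other. They define the dual pair
\[
G:=A\cap\Sp(W),\qquad G':=A'\cap\Sp(W).
\]
The algebraic theory starts from a choice of Cartan involution, that is, of the adjoint $x\mapsto x^\sigma$ for a Euclidean inner product $(\,,\,)$ on $W$, subject to
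\[
\sigma\circ\tau=\tau\circ\sigma,\qquad \sigma(A)=A,\qquad\sigma(A')=A'.
\]
Any such choice will do. Let $C$ be the group of orthogonal elements of $\Sp(W)$, and put $K:=G\cap C$ and $K':=G'\cap C$. A tilde denotes the inverse image in the metaplectic double cover of $\Sp(W)$. The groups $\wt G$ and $\wt G'$ commute. Write $\mathfrak g$ for the complexified Lie algebra of $G$.

Let $\omega$ be the smooth oscillator representation attached to a nontrivial unitary character of $\R$, and let $\omega^\alg$ be its dense subspace of $\wt C$-finite vectors. Let $\Irr(\wt G)$ be the set of isomorphism classes of irreducible Casselman--Wallach representations of $\wt G$, and let $\pi^\alg$ be the $(\mathfrak g,\wt K)$-module of $\pi\in\Irr(\wt G)$. Put
\begin{align*}
\sR^\infty(\wt G)&:=\{\pi\in\Irr(\wt G)\mid \mathrm{Hom}_{\wt G}(\omega,\pi)\neq0\},\\
\sR^\alg(\wt G)&:=\{\pi\in\Irr(\wt G)\mid \mathrm{Hom}_{\mathfrak g,\wt K}(\omega^\alg,\pi^\alg)\neq0\},
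\end{align*}
where homomorphisms in the first line are continuous. The same definitions apply to $\wt G'$, and to $\wt G\times\wt G'$ with $\pi\widehat\otimes\pi'$ in place of $\pi$. Howe's theorems \cite[Theorems 1 and 2.1]{Ho} say that, for $*=\infty$ and for $*=\alg$, the set $\sR^*(\wt G\times\wt G')$ is the graph of a bijection from $\sR^*(\wt G)$ to $\sR^*(\wt G')$. By density of $\omega^\alg$, each smooth set is contained in its algebraic counterpart.

\begin{thm}\label{main}
For every dual pair $(G,G')$,
\begin{gather*}
\sR^\infty(\wt G)=\sR^\alg(\wt G),\qquad \sR^\infty(\wt G')=\sR^\alg(\wt G'),\\
\sR^\infty(\wt G\times\wt G')=\sR^\alg(\wt G\times\wt G').
\end{gather*}
\end{thm}

This is \cite[Conjecture 1.2]{BS}; see also \cite[Section 4]{SZ2}. Bao and Sun prove it when there is no quaternionic factor of type I \cite[Theorem 1.3]{BS}, and also for $(\Sp(p,q),\mathrm O^*(2n))$ with $p+q\le n$. They go through the classification of irreducible pairs. For type II they use Godment--Jacquet integrals and Kudla's persistence principle. For type I they compare smooth and algebraic first occurrence indices, using the conservation relations of Sun and Zhu \cite{SZ1} and first occurrences of characters computed by Adams--Barbasch and by Paul.

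None of those results is needed here, and there is no division into cases. We show instead that the algebraic homomorphisms themselves are continuous. Call a linear map on $\omega^\alg$ \emph{$\wt K'$-finite} if it vanishes on all but finitely many $\wt K'$-isotypic components.

\begin{thm}\label{auto}
Let $\pi\in\Irr(\wt G)$. Every $\wt K'$-finite $(\mathfrak g,\wt K)$-homomorphism $\omega^\alg\to\pi^\alg$ extends to a continuous $\wt G$-homomorphism $\omega\to\pi$.
\end{thm}

After embedding $\pi$ in a principal series, such a homomorphism is given by eigenfunctionals of the solvable part of an Iwasawa decomposition. In the Fock model the homogeneous components of an eigenfunctional obey a three-term recurrence. The recurrence has an almost conserved energy, and the energy is positive by a matrix inequality. This forces polynomial growth, which is continuity.

Several of these devices are borrowed. Working with one $\wt K'$-type at a time in the Fock model comes from \cite{Ho}. The reduction to a minimal parabolic subgroup is standard, and is applied to theta lifting in \cite{GX}. The energy is a variant of the Tur\'an determinants used for Jacobi matrices (\emph{cf.}\ \cite{Sw}). Lemma \ref{symbol} is the usual comparison with Berezin's anti-Wick quantization (\emph{cf.}\ \cite[Chapter 2]{Fo}), and identity \eqref{casimir} is the classical form of the well-known relation between the Casimir operators of $G$ and $G'$.

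The matrix inequality is proved in Section \ref{secmatrix} and carried over to the Fock model in Section \ref{secfock}. The recurrence is estimated in Section \ref{seceigen}, and the two theorems are deduced in Section \ref{secproof}.

\section{A matrix inequality}\label{secmatrix}

Define $J\in\End_\R(W)$ by $\langle u,v\rangle_W=(u,Jv)$. Then $J^\sigma=-J$ and $x^\tau=J^{-1}x^\sigma J$. As $\sigma$ and $\tau$ commute, $J^2$ is a scalar, necessarily negative. Rescale the inner product so that $J^2=-1$. Then $J$ is orthogonal, and
\[
\alpha(x):=JxJ^{-1}=(x^\tau)^\sigma
\]
is an automorphism of order at most two which commutes with $\sigma$ and preserves $A$ and $A'$. The real Lie algebra of $G$ is
\[
\mathfrak g_0=\{x\in A\mid \alpha(x)=-x^\sigma\}=\mathfrak k_0\oplus\mathfrak p_0,
\]
where $\mathfrak k_0$ and $\mathfrak p_0$ consist of the skew-symmetric and the symmetric elements. Likewise $\mathfrak g_0'=\mathfrak k_0'\oplus\mathfrak p_0'$.

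By Wedderburn's theorem we may write
\[
W=\bigoplus_\nu \mathrm M_{p_\nu\times p'_\nu}(\mathbb D_\nu),\qquad
A=\prod_\nu \mathrm M_{p_\nu}(\mathbb D_\nu),\qquad
A'=\prod_\nu \mathrm M_{p'_\nu}(\mathbb D_\nu),
\]
with $\mathbb D_\nu\in\{\R,\C,\mathbb H\}$, where $A$ acts on the left and $A'$ on the right. Products and traces are taken blockwise, and $\dagger$ is the conjugate transpose. We may also arrange that $(u,v)=\re\tr(uv^\dagger)$, so that $\sigma=\dagger$ on $A$ and $A'$. Indeed, $W$ is an orthogonal sum of simple $A$-modules because $A$ is $\sigma$-stable. A symmetric endomorphism of a simple module is a real scalar. Hence isomorphic summands are isometrically isomorphic, and the adjoint on the commutant $\mathbb D$ of a summand is the standard conjugation. Each summand is thus a standard space $\mathbb D^p$.

Give $A$ and $A'$ the inner product $(x,y):=\re\tr(xy^\dagger)$, and write $|\cdot|$ for all the Euclidean norms. Since $\re\tr$ is invariant under cyclic permutations,
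\begin{equation}\label{pairing}
(xu,v)=(x,vu^\dagger),\qquad (uy,v)=(y,u^\dagger v)\qquad(x\in A,\ y\in A',\ u,v\in W).
\end{equation}
Automorphisms of the real algebras $A$ and $A'$ preserve $\re\tr$, so $\alpha$ is an isometry of each. Together with \eqref{pairing} and $(\alpha(x)Ju,Jv)=(xu,v)$, this gives
\begin{equation}\label{alpha}
\alpha(vu^\dagger)=(Jv)(Ju)^\dagger,\qquad \alpha(u^\dagger v)=(Ju)^\dagger(Jv).
\end{equation}

Fix an Iwasawa decomposition $\mathfrak g_0=\mathfrak k_0\oplus\mathfrak s$, where $\mathfrak s=\mathfrak a\oplus\mathfrak n$. As $\mathrm{ad}(\mathfrak a)$ consists of symmetric operators, $\mathfrak a$, $\mathfrak n$ and $\mathfrak n^\dagger$ are mutually orthogonal. Choose orthonormal bases of $\mathfrak a$ and $\mathfrak n$. To a basis vector $H\in\mathfrak a$ attach the pair $(H,0)$, and to a basis vector $E\in\mathfrak n$ the pair $\bigl((E+E^\dagger)/\sqrt2,\,(E-E^\dagger)/\sqrt2\bigr)$. List these pairs as $(X_i,Y_i)$. Then
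\begin{itemize}
\item the $X_i$ form an orthonormal basis of $\mathfrak p_0$;
\item the nonzero $Y_i$ are orthonormal vectors of $\mathfrak k_0$;
\item $X_i+Y_i\in\mathfrak s$ for all $i$.
\end{itemize}
Let $\{Y'_j\}$ be an orthonormal basis of $\mathfrak k_0'$. With $\mathbf i:=\sqrt{-1}$, define quadratic functions on $W$ by
\[
h_X(w):=(Xw,Jw)\quad(X\in\mathfrak{sp}(W)),\qquad q_i(w):=(X_iw,w)+\mathbf i\,h_{X_i}(w).
\]

\begin{lem}\label{matrix}
There is a constant $c_0>0$ such that, for all $w\in W$,
\[
\sum_i\bigl(|q_i(w)|^2-h_{Y_i}(w)^2\bigr)+\frac32\sum_j h_{Y'_j}(w)^2\ \ge\ c_0|w|^4 .
\]
\end{lem}

\begin{proof}
Put $v:=Jw$ and
\[
a:=ww^\dagger\in A,\qquad b:=vw^\dagger\in A,\qquad b':=w^\dagger v\in A'.
\]
By \eqref{alpha}, we have $\alpha(a)=vv^\dagger$, $b\in\mathfrak g_0$ and $b'\in\mathfrak g_0'$. The orthogonal projection of $a$ to $\mathfrak p_0$ is $a_0:=\frac12(a-\alpha(a))$. Let $b_\pm:=\frac12(b\pm b^\dagger)$, and define $b'_\pm$ in the same way. By \eqref{pairing} and Bessel's inequality, the left side of the lemma is at least
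\begin{equation}\label{lower}
|a_0|^2+|b_+|^2-|b_-|^2+\tfrac32|b'_-|^2 .
\end{equation}
Cyclicity of $\re\tr$ gives
\begin{gather}
|b_+|^2-|b_-|^2=\re\tr(vw^\dagger vw^\dagger)=|b'_+|^2-|b'_-|^2,\label{casimir}\\
2|a_0|^2=|a|^2-\re\tr(ww^\dagger vv^\dagger)=|a|^2-|b'_+|^2-|b'_-|^2.\notag
\end{gather}
So \eqref{lower} equals $\frac12|a|^2+\frac12|b'_+|^2$. Finally, $|w|^2=(1,a)\le|1|\,|a|$, where $1$ is the unit of $A$.
\end{proof}

\section{The Fock model}\label{secfock}

We use the Fock model in the following standard form (see \cite[Chapters 1 and 4]{Fo}, and \cite[Appendix to V.3]{RS} for the topology). There is a real linear isometry $z=(z_1,\dots,z_N)\colon W\to\C^N$, carrying $J$ to $\pm\mathbf i$, and an identification
\[
\omega^\alg=\cP:=\C[z_1,\dots,z_N]=\bigoplus_{n\ge0}\cP_n,
\]
where $\cP_n$ is the part of degree $n$. Put $\langle f,g\rangle:=\int f\bar g\,d\gamma$, where $\gamma$ is the probability measure on $\C^N$ with density proportional to $e^{-|z|^2}$. The $\cP_n$ are mutually orthogonal, and $\partial_k:=\partial/\partial z_k$ is the adjoint of $z_k$. Moreover:
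\begin{itemize}
\item $\omega$ is the completion of $\cP$ for the norms $\sum_n(n+1)^r\|f_n\|$, $r\ge0$, where $f_n$ is the component of $f$ in $\cP_n$;
\item $\wt C$ acts unitarily on each $\cP_n$;
\item there is a real constant $\kappa\ne0$ such that, for all $X\in\mathfrak{sp}(W)$, the operator $\omega(X)$ is obtained from the polynomial $\mathbf i\kappa h_X$ in $z,\bar z$ by replacing $\bar z_k$ with $\partial_k$ and symmetrizing each product. In particular $\omega(X)^*=-\omega(X)$.
\end{itemize}

An operator $D$ on $\cP$ has \emph{order at most $r$} if it is a linear combination of products of at most $r$ of the operators $z_k,\partial_k$. The norm of $z_k$ or $\partial_k$ on $\cP_n$ is at most $\sqrt{n+1}$, so such an operator satisfies
\begin{equation}\label{order}
\|Df\|=O\bigl(n^{r/2}\|f\|\bigr)\qquad(f\in\cP_n,\ n\ge1).
\end{equation}
The commutator of two operators of order at most two again has order at most two. The \emph{symbol} of an operator of order at most two is the quadratic polynomial obtained by dropping the terms of lower order and replacing $\partial_k$ with $\bar z_k$.

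\begin{lem}\label{symbol}
If $D$ has order at most two and symbol $d$, then
\[
\|Df\|^2=\int|d|^2|f|^2\,d\gamma+O\bigl(n^{3/2}\|f\|^2\bigr)\qquad(f\in\cP_n,\ n\ge1).
\]
\end{lem}

\begin{proof}
For multi-indices $\beta,\mu$ we have $\int\bar z^\beta z^\mu|f|^2d\gamma=\langle\partial^\beta z^\mu f,f\rangle$. Thus the integral is $\langle D_0f,f\rangle$, where $D_0$ arises from $|d|^2$ by replacing each $\bar z^\beta z^\mu$ with $\partial^\beta z^\mu$. By the commutation relations, $D^*D-D_0$ has order at most three. Now apply \eqref{order}.
\end{proof}

The form $(u,v)+\mathbf i(u,Jv)$ is Hermitian for the complex structure $J$, and $X_i$ anticommutes with $J$. Hence $q_i$ is a quadratic polynomial in $z$ alone or in $\bar z$ alone. As $2\mathbf i\,h_{X_i}=q_i-\bar q_i$, we may write
\[
\omega(X_i)=L_i-L_i^*,\qquad \omega(Y_i)=2B_i .
\]
Here $L_i$ is a quadratic form in the $\partial_k$, and its symbol has absolute value $\frac12|\kappa q_i|$. The operator $B_i$ preserves the degree, satisfies $B_i^*=-B_i$, and its symbol has absolute value $\frac12|\kappa h_{Y_i}|$.

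\begin{lem}\label{positive}
Let $\cP'$ be a sum of finitely many $\wt K'$-isotypic components of $\cP$. There is a constant $c_1>0$ such that, for all large $n$ and all $f\in\cP'\cap\cP_n$,
\[
\sum_i\bigl(\|L_if\|^2-\|B_if\|^2\bigr)\ \ge\ c_1n^2\|f\|^2 .
\]
\end{lem}

\begin{proof}
By Lemmas \ref{matrix} and \ref{symbol},
\begin{multline*}
4\sum_i\bigl(\|L_if\|^2-\|B_if\|^2\bigr)+\frac32\sum_j\|\omega(Y_j')f\|^2\\
\ge\ \kappa^2c_0\int|z|^4|f|^2d\gamma-O\bigl(n^{3/2}\|f\|^2\bigr).
\end{multline*}
In polar coordinates the integral is seen to be $(n+N)(n+N+1)\|f\|^2$. The operators $\omega(Y'_j)$ are bounded on $\cP'$, since only finitely many $\wt K'$-types occur in it. The lemma follows.
\end{proof}

\section{Eigenfunctionals}\label{seceigen}

The following proposition is the main step of the proof.

\begin{prop}\label{eigen}
Let $\ell\colon\cP\to\C$ be a $\wt K'$-finite linear functional. Suppose that $\ell\circ\omega(Z)\in\C\,\ell$ for all $Z\in\mathfrak s$. Then $\ell$ extends continuously to $\omega$.
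\end{prop}

\begin{proof}
Define $u_n\in\cP_n$ by $\ell(f)=\langle f,u_n\rangle$ for $f\in\cP_n$. It suffices to bound $\|u_n\|$ by a polynomial in $n$. The $\wt K'$-isotypic components of $\cP$ are graded and mutually orthogonal, so all the $u_n$ lie in one space $\cP'$ as in Lemma \ref{positive}.

Apply the hypothesis to $Z=X_i+Y_i$, for which $\omega(Z)=L_i-L_i^*+2B_i$. Taking adjoints, we find constants $\lambda_i\in\C$ such that
\begin{equation}\label{recurrence}
L_iu_{n+2}+B_iu_n=L_i^*u_{n-2}-B_iu_n+\lambda_iu_n\qquad(n\ge2).
\end{equation}
Define the energy
\begin{align}
Q_n&:=\sum_i\bigl(\|L_iu_{n+2}+B_iu_n\|^2-\|B_iu_n\|^2+\|L_iu_n\|^2\bigr)\label{energy1}\\
&\phantom{:}=\sum_i\bigl(\|L_iu_{n+2}\|^2+2\re\langle L_iu_{n+2},B_iu_n\rangle+\|L_iu_n\|^2\bigr).\label{energy2}
\end{align}
By \eqref{energy1} and Lemma \ref{positive},
\begin{equation}\label{coercive}
Q_n\ge c_1n^2\|u_n\|^2\qquad\text{for all large }n.
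\end{equation}

We now compare $Q_n$ with $Q_{n-2}$. Write $\approx$ for equality up to an error $O\bigl(n(\|u_n\|^2+\|u_{n-2}\|^2)\bigr)$. Fix $i$ and omit it from the notation. Then
\begin{align*}
\|Lu_{n+2}+Bu_n\|^2-\|Bu_n\|^2
&\approx\|L^*u_{n-2}-Bu_n\|^2-\|Bu_n\|^2\\
&=\langle LL^*u_{n-2},u_{n-2}\rangle-2\re\langle LBu_n,u_{n-2}\rangle\\
&\approx\langle L^*Lu_{n-2},u_{n-2}\rangle-2\re\langle BLu_n,u_{n-2}\rangle\\
&=\|Lu_{n-2}\|^2+2\re\langle Lu_n,Bu_{n-2}\rangle .
\end{align*}
The first line uses \eqref{recurrence}, and \eqref{order} for $L^*$ and $B$. The third uses \eqref{order} for $[L,L^*]$ and $[L,B]$, which have order at most two. The last uses $B^*=-B$. Add $\|Lu_n\|^2$ to both ends and sum over $i$. By \eqref{energy1} and \eqref{energy2}, the result is
\[
Q_n\approx Q_{n-2}.
\]

In view of \eqref{coercive}, there is therefore a constant $c_2>0$ with
\[
Q_n-Q_{n-2}\le\frac{c_2}{n}\,(Q_n+Q_{n-2})
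\]
for all large $n$. Hence $0\le Q_n\le(1+4c_2/n)\,Q_{n-2}$ for all large $n$, and so $Q_n=O(n^{4c_2})$. By \eqref{coercive} again, $\|u_n\|$ grows at most polynomially.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{auto}}\label{secproof}

Let $S$ be the connected subgroup of $\wt G$ with Lie algebra $\mathfrak s$, so that $\wt G=S\wt K$. Casselman's subrepresentation theorem \cite[Section 3.8]{Wa1} and the Casselman--Wallach theorem (\cite{Ca}, \cite[Chapter 11]{Wa2}) say that every $\pi\in\Irr(\wt G)$ is isomorphic to a closed subrepresentation of a smooth principal series. The latter is induced from an irreducible finite-dimensional representation $V$ of a minimal parabolic subgroup containing $S$, and $S$ acts on $V$ by a character. Thus, for some character $\chi$ of $S$, we may regard $\pi$ as a closed subrepresentation of
\[
I:=\{\varphi\in C^\infty(\wt G,V)\mid\varphi(sg)=\chi(s)\varphi(g)\text{ for all }s\in S,\ g\in\wt G\},
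\]
with the $C^\infty$ topology and the action by right translation.

\begin{proof}[Proof of Theorem \ref{auto}]
Let $T\colon\cP\to\pi^\alg\subset I$ be a $\wt K'$-finite $(\mathfrak g,\wt K)$-homomorphism, and put $\ell(f):=(Tf)(1)\in V$. Then
\[
\ell(\omega(Z)f)=d\chi(Z)\,\ell(f)\qquad(Z\in\mathfrak s,\ f\in\cP).
\]
By Proposition \ref{eigen}, applied to each coordinate, $\ell$ extends to a continuous map $\omega\to V$. The displayed identity then holds on $\omega$ by density. As $S$ is connected, it integrates to $\ell(\omega(s)f)=\chi(s)\ell(f)$ for $s\in S$. Hence
\[
(T^\infty f)(g):=\ell(\omega(g)f)
\]
defines a continuous $\wt G$-homomorphism $T^\infty\colon\omega\to I$. For $f\in\cP$, the functions $T^\infty f$ and $Tf$ agree on $\wt K$, and therefore on $\wt G=S\wt K$. So $T^\infty$ extends $T$. Its image lies in $\pi$, because $\cP$ is dense in $\omega$ and $\pi$ is closed in $I$.
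\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi\in\sR^\alg(\wt G)$, and take a nonzero $(\mathfrak g,\wt K)$-homomorphism $T\colon\cP\to\pi^\alg$. It is nonzero on some $\wt K'$-isotypic component of $\cP$. The projection $e$ onto that component commutes with $\mathfrak g$ and $\wt K$, so $T\circ e$ is a nonzero $\wt K'$-finite homomorphism. By Theorem \ref{auto}, $\pi\in\sR^\infty(\wt G)$. This gives the first equality, and the second follows by exchanging $G$ and $G'$.

By Howe's theorems, $\sR^\infty(\wt G\times\wt G')\subset\sR^\alg(\wt G\times\wt G')$ are now the graphs of two maps with the same domain. They are therefore equal.
\end{proof}

\begin{rem}
Theorem \ref{auto} also compares the full theta lifts. Let $\mathcal N^\infty\subset\omega$ and $\mathcal N^\alg\subset\cP$ be the common kernels of all smooth and of all algebraic homomorphisms to $\pi$, respectively. Clearly $\mathcal N^\alg\subset\mathcal N^\infty$. If $f\in\cP$ and $Tf\neq0$ for an algebraic homomorphism $T$, then $T(ef)\ne0$ for some $\wt K'$-isotypic projection $e$, and $T\circ e$ extends to $\omega$. Hence $\mathcal N^\infty\cap\cP=\mathcal N^\alg$. In other words, the natural surjection from the algebraic full theta lift of $\pi$ onto the Harish-Chandra module of the smooth one (see \cite[Section 4.2]{GW}) is an isomorphism.
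\end{rem}

\end{document}
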